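\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Quad}{Quad}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\res}{res}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\tld}{\widetilde}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{propdef}[thm]{Proposition-definition}
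\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title{Witt and Cohomological Invariants of $I^3$ in Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garrel determined the Witt and mod 2 cohomological invariants of $I^n$. For $n=3$ we solve the same problem for forms of any fixed dimension, over any field of characteristic not 2. We deduce the mod 2 cohomological invariants of all split spin groups.
\end{abstract}

\section*{Introduction}

The invariants of quadratic forms of dimension $m$, with or without a condition on the discriminant, were computed by Serre \cite{GMS}. The next case is that of $\Quad_m\cap I^3$, where the Clifford invariant is also trivial, or of the closely related torsors under $\Spin_m$. Here the cohomological invariants were known in degree at most 3, by work of Rost and Merkurjev (see \cite{GMS}), and for $m\le 12$, by work of Rost and Garibaldi, in some cases assuming that $-1$ is a square \cite{Ro,Gar}. The same sources construct some invariants for $m=13,14$. They rely on explicit parametrizations, and none is known for $m\ge 15$ (see \cite{RS}). Over $\R$, the rank of the group of Witt invariants was recently found in \cite{MMW}.

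Garrel \cite[thm 4.9]{G} solved the problem with no bound on the dimension: every Witt or cohomological invariant of $I^n$ is uniquely a possibly infinite combination of explicit invariants $g_n^j$ of degree $nj$. For an extension of his method to Milnor--Witt K-theory, see \cite{Wit}.

We determine the Witt and cohomological invariants of $\Quad_m\cap I^3$, and of its analogue in odd dimension, for every $m$ (theorem \ref{thm_main}). Garrel's theorem for $I^3$ is the limit $m\to\infty$. The answer is simplest for $m=2r+1$. When $3j>r$, the restriction of $g_3^j$ becomes divisible by $\{-1\}^{3j-r}$, and after these divisions one obtains a basis, with degrees
\[ \min(3j,r),\qquad 0\le j\le \lfloor r/4\rfloor+\lfloor (r+1)/4\rfloor . \]
In even dimension some of the degrees go up by one, and there is one more summand, not free in general, when $m\equiv 0,2 \pmod{12}$. In particular, the cohomological invariants of degree $d$ are exactly those of $I^3$ once $m\ge 2d+3$, and this bound is optimal for all $d\ge10$ (corollary \ref{cor_stable}). We also obtain all mod 2 cohomological invariants of $\Spin_m$ (theorem \ref{thm_spin}). For $I^n$ with $n\ge4$ we prove much less, namely stability in an exponential range, in characteristic 0 (proposition \ref{prop_higher}).

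In place of a parametrization we use a chain lemma for split tensor products of quaternion algebras, valid up to extensions of odd degree (theorem \ref{thm_chain}). The idea of proving such a statement by computing a Chern number on a tower of projective bundles is due to Rost (see \cite{HW}), and we carry out the computation with divided difference operators like those of Demazure \cite{Dem}. For other chain lemmas for products of quaternion algebras, see \cite{Cha}. It follows that invariants are detected on families indexed by self-orthogonal binary codes. This is an analogue of Quillen's detection theorem in topology \cite{Qui}; the link between spin groups and codes is studied in \cite{Woo}. We solve the resulting combinatorial problem with the help of a theorem of Li and Blokhuis--Brouwer, and we construct the new invariants from Becher's Pfister factor theorem.

\section*{Notations and some preliminaries}

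We fix a field $k$ of characteristic not 2, and $K$ ranges over its extensions. We use the Milnor conjecture and the standard theory of quadratic forms freely \cite{EKM}. As in \cite{G}, $A(K)$ is either the Witt ring $W(K)$ or $H(K)=H^*(K,\Z/2)$. Accordingly $\{t\}$ is $\qf{1,-t}$ or the class of $t$ in $H^1$, and $\delta$ is 1 or 0. We put $\rho=\{-1\}$, so that
\[ \{st\}=\{s\}+\{t\}-\delta\{s\}\{t\},\qquad \{t\}^2=\rho\{t\}. \]
For a functor $X$ on extensions of $k$, $\Inv(X,A)$ is the $A(k)$-module of natural maps $X\to A$. An invariant has \emph{degree} $d$ if it takes values in $I^d$, respectively $H^d$. We need two facts from \cite[\S\S 9, 16, 27]{GMS}.
\begin{itemize}
\item[(A)] An invariant over $K$ of $d$-tuples of square classes is uniquely of the form $\sum_I c_I\prod_{i\in I}\{t_i\}$, with $I\subset\{1,\dots,d\}$ and $c_I\in A(K)$. If it takes values in $I^N$, then $c_I\in I^{N-d}(K)$, as one sees by taking residues.
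\item[(B)] An element of $A(K(T))$ which is unramified on the affine line lies in $A(K)$. For any element of $H(K(T))$, the corestrictions of the residues on the projective line add up to 0.
\end{itemize}
Extensions of odd degree and purely inseparable extensions are injective on $A$. We may therefore assume $K$ perfect when applying (B). The completion of $K(T)$ at a closed point $P$ is then a Laurent series field over $K(P)$, as a $K$-algebra.

For even $m$, let $X_m(K)\subset I^3(K)$ be the set of classes represented by a form of dimension $m$, so that $X_m\simeq\Quad_m\cap I^3$. For odd $m$, let $X_m(K)$ be the set of classes in $I^3(K)$ represented by some $\qf1\perp q$ with $\dim q=m$. Then $X_m\subset X_{m+1}$, and $X_m$ is identified with the image of $H^1(-,\Spin_m)$ in $H^1(-,\mathrm{SO}_m)$, the groups being split. If $m$ is even and $\alpha\in\Inv(X_m,A)$, then (A) defines an invariant $\tld\alpha$ by
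\[ \alpha(\qf t x)=\alpha(x)+\{t\}\tld\alpha(x). \]
Expanding $\alpha(\qf{st}x)$ gives $\tld{\tld\alpha}=-\delta\tld\alpha$, as in \cite[\S7]{G}. If $m$ is odd, $\tld\alpha$ is defined on $X_{m-1}$.

We write $g^j=g_3^j$, and use the following properties \cite[\S1, 2.2, 4.4, 4.6, 7.7]{G}. The Witt invariant $g^j$ is a combination, with universal integer coefficients, of the exterior powers of the lift of $x$ to a virtual form of dimension 0. The cohomological invariant $g^j$ is obtained from it by applying $e_{3j}$. If $-1$ is a square and the $\varphi_i$ are 3-fold Pfister forms, it sends $\sum_{i=1}^j\qf{t_i}\varphi_i$ to $\prod_i e_3(\varphi_i)$. Finally, on $I^3(\R)=8\Z$ the Witt invariant is given by
\[ g^j(8z)=8^j\gamma_j(z),\qquad \gamma_j(z)=\binom{z+\lfloor (j-1)/2\rfloor}{j}. \]
The function $\gamma_j$ vanishes on the first $j$ terms of the sequence $0,1,-1,2,-2,\dots$ and equals 1 on the next one. We define $J_m\subset\Z$ by $X_m(\R)=8J_m$. It consists of the first $N_m+1$ terms of this sequence, where
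\[ N_m=2\left\lfloor \frac m8\right\rfloor \quad(m\text{ even}),\qquad
N_m=\left\lfloor \frac{m-1}8\right\rfloor+\left\lfloor \frac{m+1}8\right\rfloor\quad(m\text{ odd}). \]
Thus the matrix $(\gamma_j(z))$, for $j\le N_m$ and $z\in J_m$, is unitriangular.

\section{A chain lemma}

Let $V$ be an $\F$-vector space of dimension $2r$ with a non-degenerate alternating form $v\cdot w$. For subspaces of $V$, isotropic means totally isotropic, and a Lagrangian is an isotropic subspace of dimension $r$. Consider a map $a:V\to K^*/K^{*2}$ such that
\[ a(v+w)=(-1)^{v\cdot w}a(v)a(w). \]
Its values on a basis $(b_i)$ of $V$ can be chosen freely. Let $C(a)$ be the algebra with generators $y_i$, where $y_i^2$ is a representative of $a(b_i)$ and $y_iy_l=(-1)^{b_i\cdot b_l}y_ly_i$. For $v=\sum_{i\in I}b_i$ put $y_v=\prod_{i\in I}y_i$. Then $y_v^2$ represents $a(v)$, and $y_vy_w=(-1)^{v\cdot w}y_wy_v$. For any symplectic basis $(e_i,f_i)$, the algebra $C(a)$ is thus the tensor product of the quaternion algebras $(a(e_i),a(f_i))$.

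\begin{defi}
We write $Y_V(K)$ for the set of maps $a$ such that $C(a)$ is split. For $v\ne0$ and $t\in K^*$ we define $t^va$ by $(t^va)(w)=t^{v\cdot w}a(w)$. If the quaternion algebra $(a(v),t)$ is split, we call $a\mapsto t^va$ a \emph{move} along $v$.
\end{defi}

Moves are reversible, and taking $e_1=v$ shows that they preserve $Y_V(K)$.

For $v\neq 0$, let $s_v$ be the transvection $w\mapsto w+(v\cdot w)v$. On the polynomial ring $\Sym(V)$ we set $\partial_vf=(s_vf-f)/v$.

\begin{lem}\label{lem_dem}
Let $w\in V$ be non-zero, and $N=2^r-1$. There are $v_1,\dots,v_N$ such that $\partial_{v_1}\cdots\partial_{v_N}(w^N)=1$.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the ideal of polynomials whose image $f_L$ in $\Sym(V/L)$ is zero for every Lagrangian $L$. It is stable under $\mathrm{Sp}(V)$, and $w^N\notin\mathfrak a$. It suffices to show that if $f\notin\mathfrak a$ is homogeneous with $0<\deg f<2^r$, then some $\partial_vf$ is not in $\mathfrak a$.

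Suppose otherwise, and choose $L$ with $f_L\neq0$. Transvections generate $\mathrm{Sp}(V)$, so $f$ is invariant modulo $\mathfrak a$, and $f_L$ is invariant under $\mathrm{GL}(V/L)$. For $v\in L$, the operator $\partial_v$ induces the derivation of $\Sym(V/L)$ given on $V/L$ by $x\mapsto v\cdot x$. So all partial derivatives of $f_L$ vanish, and $f_L$ is the square of an invariant polynomial. By Dickson's theorem \cite{Dic}, the invariants of $\mathrm{GL}_r(\F)$ are generated in degrees $2^r-2^i$ with $0\le i<r$. Hence $\deg f\ge 2\cdot 2^{r-1}$, a contradiction.
\end{proof}

\begin{prop}\label{prop_degenerate}
Let $r\ge1$ and $a\in Y_V(K)$. Over some extension of odd degree, a sequence of moves takes $a$ to an element $a'$ with $a'(v)=1$ for some $v\ne0$.
\end{prop}

\begin{proof}
Write $C=C(a)=\End(M)$ with $\dim M=2^r$. Take $v_1,\dots,v_N$ as in lemma \ref{lem_dem}, for $w=b_1$. We construct a tower of $\mathbb P^1$-bundles $Z_N\to\dots\to Z_0=\operatorname{Spec}K$. Each $Z_j$ carries line bundles $\cL_i$ and maps $y_i:\cL_i\to C\otimes\cO$, for $1\le i\le 2r$. By taking products we get $y_v:\cL_v\to C\otimes\cO$ for all $v\in V$.

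On $Z_0$ we use the generators of $C$. Given the data on $Z_{j-1}$, put $v=v_j$ and let $Z_j$ be the bundle of lines in $\cO\oplus\cL_v$. Let $z:\cO(-1)\to C\otimes\cO$ be the restriction of $(1,y_v)$. We replace $(\cL_i,y_i)$ by $(\cL_i\otimes\cO(-1),y_iz)$ if $b_i\cdot v=1$, and simply pull it back otherwise.

Let $\phi_j:\Sym(V)\to \mathrm{CH}(Z_j)/2$ be the ring morphism with $\phi_j(b_i)=c_1(\cL_i)$, and let $h=c_1(\cO(1))$. We have $\phi_j(w)=\phi_{j-1}(w)+(v\cdot w)h$ for $w\in V$, and $h^2=h\,\phi_{j-1}(v)$. It follows that
\[ \phi_j(f)=\phi_{j-1}(f)+h\,\phi_{j-1}(\partial_vf) \]
for all $f$. So the push-forward of $\phi_j(f)$ to $Z_{j-1}$ is $\phi_{j-1}(\partial_vf)$, and $c_1(\cL_1)^N$ has odd degree on $Z_N$.

Fix a non-zero $x\in M$. Applying $y_1$ to $x$ gives a section of the bundle $\cL_1^\vee\otimes (M/Kx)$ on $Z_N$, which has rank $N$. Its top Chern class has odd degree, and is represented by a cycle on the zero locus of the section \cite[14.1]{Ful}. The section therefore vanishes at a closed point of odd degree.

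We now work over the residue field of this point, and trivialize the line bundles. At step $j$ we have $z=s+ty_v$ with $(s,t)\ne(0,0)$. Suppose that the $y_i$ at stage $j-1$ satisfy the relations of $C(a')$, where $a'$ is obtained from $a$ by moves, and put $\nu=s^2-t^2y_v^2$. If $\nu=0$, then $a'(v)=1$ and we are done. Otherwise, note that $z$ commutes with $y_i$ when $b_i\cdot v=0$, while $(y_iz)(y_lz)=\nu y_iy_l$ when $b_i\cdot v=b_l\cdot v=1$. So the new $y_i$ satisfy the relations of $C(\nu^va')$, and $a'\mapsto\nu^va'$ is a move. If we reach stage $N$, then $x$ is an eigenvector of $y_1$, so the non-zero scalar $y_1^2$ is a square.
\end{proof}

\begin{thm}\label{thm_chain}
Any two elements of $Y_V(K)$ are connected by moves over some extension of odd degree.
\end{thm}

\begin{proof}
We show by induction on $r$ that any $a$ can be moved to the element which equals 1 on a given symplectic basis $(e_i,f_i)$. By proposition \ref{prop_degenerate} we may assume that $a(v)=1$ for some $v\neq0$. Every $t$ then gives a move along $v$, so for any given $w$ with $v\cdot w=1$ we can arrange that $a(w)=1$. Choose $w$ with $v\cdot w=e_1\cdot w=1$. A move along $w$ then gives $a(e_1)=1$, and a move along $e_1$ gives $a(f_1)=1$ as well. The restriction of $a$ to $V'=\qf{e_1,f_1}^\perp$ now lies in $Y_{V'}$, and moves along vectors of $V'$ do not change $a(e_1)$ or $a(f_1)$.
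\end{proof}

\section{Residues and symbols}

\begin{lem}\label{lem_move}
Let $c\in K^*$. Let $\beta$ be an invariant over $K$, with values in $A$, of the square classes $t$ such that $(c,t)$ is split. If $\beta(t)=\beta(1)$ over all fields in which $c$ is a square, then $\beta$ is constant.
\end{lem}

\begin{proof}
We may assume that $\beta(1)=0$. It is enough to prove that $\beta(x^2-c)=0$ for $x$ in a perfect extension $K'$ where $c$ is not a square. Consider $\beta(T^2-c)\in A(K'(T))$. It vanishes in the completion at the point $T^2=c$, by hypothesis. In the completion at any other closed point $P$ of the affine line, $T^2-c$ has the same square class as its value at $P$, so $\beta(T^2-c)$ comes from $K'(P)$. By (B) it is constant. The completions at $x$ and at infinity show that this constant equals both $\beta(x^2-c)$ and $\beta(1)$.
\end{proof}

Let $S\subset V$ be isotropic of dimension $d$, and let $Y^S\subset Y_V$ be defined by $a_{|S}=1$. Any $a\in Y^S$ induces an element $\bar a\in Y_{S^\perp/S}$. Choose a symplectic basis with $S=\qf{e_1,\dots,e_d}$, and put $t_i=a(f_i)$. Then $a\mapsto(\bar a,t_1,\dots,t_d)$ identifies $Y^S(K)$ with $Y_{S^\perp/S}(K)\times(K^*/K^{*2})^d$. By (A), any $\alpha\in\Inv(Y_V,H)$ is given on $Y^S$ by
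\[ \alpha(a)=\sum_I\alpha_I(\bar a)\prod_{i\in I}\{t_i\}. \]
We define the \emph{residue} $\res_S\alpha\in\Inv(Y_{S^\perp/S},H)$ as the top coefficient $\alpha_{\{1,\dots,d\}}$. Another choice of basis changes the $\{t_i\}$ by a matrix in $\mathrm{GL}_d(\F)$ and by adding functions of $\bar a$. Since $\{t\}^2=\rho\{t\}$, the residue is unchanged. For $S\subset S'$ we have $\res_{S'}=\res_{S'/S}\circ\res_S$. When $S=\qf v$ we write $Y^v$ and $\res_v$.

\begin{defi}
An invariant $\alpha\in\Inv(Y_V,H)$ has \emph{order} $\le d$ if $\res_S\alpha=0$ whenever $\dim S>d$.

We write $E^d(V)$ for the space of $\F$-valued functions $f$ on the isotropic subspaces of dimension $d$ with the following property: for every isotropic $S$ of dimension $d-1$, the map $v\mapsto f(S+\qf v)$, extended by $0\mapsto0$, is linear on $S^\perp/S$.
\end{defi}

Every invariant has order $\le r$, and only 0 has order $\le-1$.

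\begin{propdef}\label{prop_symbol}
If $\alpha$ has order $\le d$, then $\res_S\alpha$ is constant when $\dim S=d$, and the function $S\mapsto\res_S\alpha$ lies in $E^d(V)\otimes H(k)$. We call it the \emph{$d$-symbol} of $\alpha$.
\end{propdef}

\begin{proof}
By transitivity of residues, it suffices to prove constancy for $d=0$ and linearity for $d=1$. Suppose that all $\res_v\alpha$ vanish. Lemma \ref{lem_move}, applied to $\beta(t)=\alpha(t^va)$, shows that $\alpha$ is unchanged by moves. It is constant by theorem \ref{thm_chain}.

Now let $\alpha$ have order $\le1$, and let $v,w\in V$ be independent. If $v\cdot w=0$, choose $a\in Y^{\qf{v,w}}(k)$. Then
\[ \alpha(s^vt^wa)=\alpha(a)+\{s\}\res_v\alpha+\{t\}\res_w\alpha, \]
and setting $s=t$ gives $\res_{v+w}\alpha=\res_v\alpha+\res_w\alpha$.

If $v\cdot w=1$, we may assume $k$ perfect. Extend an element of $Y_{\qf{v,w}^\perp}(k)$ to $a\in Y_V(k(T))$ by $a(v)=T$ and $a(w)=1-T$, so that $a(v+w)=T(T-1)$. As in lemma \ref{lem_move}, $\alpha(a)$ is unramified away from $0$, $1$ and $\infty$. In the completions at these three points, $a$ lies respectively in $Y^w$, $Y^v$ and $Y^{v+w}$, with a uniformizer as coordinate $t_1$. So the residues of $\alpha(a)$ are $\res_w\alpha$, $\res_v\alpha$ and $\res_{v+w}\alpha$. Their sum is zero by (B).
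\end{proof}

\begin{coro}\label{cor_detect}
An element of $\Inv(Y_V,A)$ which vanishes on $Y^L$ for every Lagrangian $L$ is zero.
\end{coro}

\begin{proof}
For $A=H$, a constant residue $\res_S\alpha$ can be read off from $Y^L$ for any $L\supset S$, so all symbols vanish by descending induction. For $A=W$, applying this to $e_d\circ\alpha$ for successive $d$ shows that $\alpha$ takes values in $\bigcap_d I^d=0$.
\end{proof}

\section{The spaces of symbols}\label{sec_comb}

In this section $m=2r+1$. We write $\eps_i$ for the standard basis of $\F^m$, $\mathbf 1$ for its sum, and $|v|$ for the number of non-zero coordinates of $v$. The vectors with $|v|$ even form a space $V_m$ on which the dot product is alternating and non-degenerate. Let $E^d_m\subset E^d(V_m)$ consist of the functions that vanish on every subspace containing a vector with $|v|=2$. Our aim is to compute these spaces.

Let $U(V)$ be the $\F$-vector space generated by the Lagrangians of $V$, with the relations $L_1+L_2+L_3=0$ whenever the $L_i$ are the three Lagrangians containing a given isotropic subspace of dimension $r-1$. Its dual is $E^r(V)$. The theorem of Li \cite{Li} and Blokhuis--Brouwer \cite{BB} states that
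\begin{equation}\label{eq_li}
\dim U(V)=(2^r+1)(2^{r-1}+1)/3 .
\end{equation}

A \emph{refinement} is a map $Q:V\to\F$ with $Q(v+w)=Q(v)+Q(w)+v\cdot w$. It is \emph{even} if its Arf invariant $\sum Q(e_i)Q(f_i)$ is zero. There are $2^{r-1}(2^r+1)$ even refinements. Let $\cB(V)$ be the algebra of $\F$-valued functions on the set of refinements. It contains the indicator function $\theta$ of the even ones and, for isotropic $S$, the indicator function $\chi_S$ of those that vanish on $S$. For independent $v,w\in S^\perp/S$ we have
\begin{equation}\label{eq_three}
\chi_{S+\qf v}+\chi_{S+\qf w}+\chi_{S+\qf{v+w}}=(1+v\cdot w)\chi_S .
\end{equation}
Let $\cU(V)$ be the span of the $\chi_L$ with $L$ Lagrangian, and $\cF_d(V)$ the span of the $\chi_S$ with $\dim S\le d$. Equivalently, $\cF_d$ is spanned by the products of at most $d$ functions $Q(v)$, for pairwise orthogonal vectors $v$. By \eqref{eq_three}, $\cU(V)$ is a quotient of $U(V)$, and for $d<r$ the space $\cF_d$ is spanned by the $\chi_S$ with $\dim S=d$.

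\begin{lem}\label{lem_theta}
\emph{(i)} If $r\ge3$, then $\theta\cF_{r-3}\subset\cU$.

\emph{(ii)} If $G\subset V$ is non-degenerate of dimension $2i$ and $3i\le r$, then every function of $Q_{|G}$ lies in $\cF_{3i}$.
\end{lem}

\begin{proof}
First let $r=3$, and put $x_i=Q(e_i)$ and $y_i=Q(f_i)$. The sum of the $\chi_L$ for the four Lagrangians $\qf{f_1+se_2+te_3,\,f_2+se_1,\,f_3+te_1}$ is
\[ \sum_{s,t\in\F}(1+y_1+sx_2+tx_3)(1+y_2+sx_1)(1+y_3+tx_1), \]
which equals $x_1(1+y_1+x_2y_2+x_3y_3)=x_1\theta$. By symmetry $Q(v)\theta\in\cU$ for all $v$. Adding the cases $v=e_1,f_1,e_1+f_1$ gives $\theta\in\cU$. In general, we apply this to $S^\perp/S$ with $\dim S=r-3$, and find that $\theta\chi_S\in\cU$. This proves (i).

Still for $r=3$, we have
\[ x_1y_1=1+\theta+Q(e_2+e_3)Q(f_2+f_3)+x_2y_3+x_3y_2\in\cF_3, \]
which gives (ii) in this case. In general, split $G$ into $i$ planes, embed them in pairwise orthogonal non-degenerate subspaces of dimension 6, and take products.
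\end{proof}

The refinements of $V_m$ are the maps $Q_u(v)=|v|/2+u\cdot v$, where $u\in\F^m$ and $|u|\equiv r+1\pmod2$. Put $\kappa(u)=(r+1-|u|)/2$. Since
\[ \sum_{v\in V_m}(-1)^{Q_u(v)}=\operatorname{Re}\left((1+\mathrm i)^{m-|u|}(1-\mathrm i)^{|u|}\right)=(-1)^{\kappa(u)}2^r, \]
$Q_u$ is even if and only if $\kappa(u)$ is even. The values of $\kappa$ are $r+1$ consecutive integers, and the even values are the $2z$ with $z\in J_m$. Let $\Omega_m\subset\F[T^{\pm1}]$ be the span of the $T^{\kappa(u)}$, and define
\[ \omega:\cB(V_m)\to\Omega_m,\qquad \omega(b)=\sum_u b(u)T^{\kappa(u)}. \]

If $D$ is a set of $p$ disjoint pairs in $\{1,\dots,m\}$, we define $\iota_D:\cB(V_{m-2p})\to\cB(V_m)$ by
\[ (\iota_Db)(u)=b(u')\prod_{\{i,l\}\in D}(u_i+u_l), \]
where $u'$ consists of the unpaired coordinates of $u$. When the product is non-zero, $|u'|$ has the required parity and $\kappa(u')=\kappa(u)$. We have $\iota_D\chi_S=\chi_{S'}$, where $S'$ is spanned by $S$ and the $\eps_i+\eps_l$ for $\{i,l\}\in D$. Moreover $\omega\circ\iota_D=0$ if $D\ne\emptyset$.

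We call $D$ a \emph{diagram} if its pairs can be deleted one at a time, the two members of each pair being adjacent when it is deleted. These are the link patterns of Temperley--Lieb theory. The number of diagrams with $p$ pairs is the ballot number $\binom mp-\binom m{p-1}$.

\begin{lem}\label{lem_cell}
For each odd $m$, let $B_m\subset\cB(V_m)$ be a family whose image under $\omega$ is linearly independent. Then the $\iota_Db$, where $D$ is a diagram and $b\in B_{m-2|D|}$, are linearly independent. They form a basis of $\cB(V_m)$ if each $\omega(B_l)$ is a basis of $\Omega_l$.
\end{lem}

\begin{proof}
After enlarging the families, it suffices to prove the last claim. The kernel of $\omega$ is spanned by the indicator functions of the pairs $\{u,u'\}$ where $u'\neq u$ is obtained from $u$ by exchanging two adjacent coordinates. These lie in the images of the maps $\iota_{\{\{i,i+1\}\}}$. So by induction the $\iota_Db$ span $\cB(V_m)$. Their number is
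\[ \sum_{p=0}^r(r-p+1)\left(\binom mp-\binom m{p-1}\right)=\sum_{p=0}^r\binom mp=4^r=\dim\cB(V_m).\qedhere \]
\end{proof}

We apply this to the functions $\mu_i(u)=u_1\cdots u_{2i}$. We have $u_l=1+Q_u(\mathbf 1+\eps_l)$, and the vectors $\mathbf 1+\eps_l$ with $l\le 2i$ span a non-degenerate subspace. So $\mu_i\in\cF_{3i}$ when $3i\le r$, by lemma \ref{lem_theta}. The identity $(1+x)^{m-2i}=(1+x)(1+x^2)^{r-i}$ shows that $\omega(\mu_i)$ is $(1+T)^{r-i}$ times a power of $T$. Hence the functions
\begin{equation}\label{eq_basis}
\iota_D\mu_i,\qquad D\text{ a diagram},\quad |D|+3i\le r-1,
\end{equation}
are linearly independent in $\cF_{r-1}(V_m)$. Their number is
\begin{equation}\label{eq_count}
\sum_{p=0}^r\left\lceil\frac{r-p}3\right\rceil\left(\binom mp-\binom m{p-1}\right)
=\sum_{\substack{p\le r\\ p\equiv r-1\ (3)}}\binom mp=\frac{4^r-1}3 .
\end{equation}
For the last equality, note that the congruence is stable under $p\mapsto m-p$, and that the sum over all $p\equiv r-1$ is $(2^m-2)/3$.

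\begin{prop}\label{prop_top}
The map $U(V)\to\cU(V)$ is bijective. The space $E_m^r$ has dimension $N_m+1-\lceil r/3\rceil$, and it is spanned by the functions
\[ \omega_z(L)=\#\{u : \kappa(u)=2z,\ Q_u(L)=0\}\bmod 2,\qquad z\in J_m. \]
\end{prop}

\begin{proof}
Put $s=\lceil r/3\rceil$. Let $\Omega'_m$ be the space of elements of $\Omega_m$ which have only even exponents and are divisible by $(1+T)^{2s}$. Its dimension is $c=|J_m|-s\ge0$. We claim that $\Omega'_m\subset\omega(\cU)$. This is clear for $r=0$, and $c=0$ for $r=1,2$.

Let $r\ge3$ and $j=\lfloor r/3\rfloor$. The $\omega(\mu_i)$ with $i<j$ span the multiples of $(1+T)^{r-j+1}$ in $\Omega_m$. By lemma \ref{lem_theta}(i), $\omega(\cU)$ contains the even parts of all these multiples. Now $r-j+1$ is $2s$ or $2s+1$, and in the first case the claim follows. In the second case, write an element of $\Omega_m'$ as $(1+T)^{2s}P$. The exponents of $P$ are even, and lie in a prescribed interval of $j+1\ge2$ integers. Adding if necessary a monomial with odd exponent in this interval makes $P$ divisible by $1+T$, without changing the even part. This proves the claim.

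Choose $B_m\subset\cU$ lifting a basis of $\Omega'_m$, and apply lemma \ref{lem_cell}. This gives
\[ \sum_{p=0}^r\left(|J_{m-2p}|-\left\lceil\frac{r-p}3\right\rceil\right)\left(\binom mp-\binom m{p-1}\right) \]
independent elements $\iota_Db$ of $\cU$. The terms $|J_{m-2p}|$ contribute the number of even refinements: to see this, apply lemma \ref{lem_cell} to the indicator functions of one point $u$ for each value of $\kappa$, and keep the basis elements with $\kappa$ even. By \eqref{eq_count} the total is
\[ 2^{r-1}(2^r+1)-(4^r-1)/3=(2^r+1)(2^{r-1}+1)/3. \]
So by \eqref{eq_li} we have $U\simeq\cU$, and the $\iota_Db$ form a basis. An element of $E^r_m$ kills those with $D\neq\emptyset$, whence $\dim E_m^r\le c$. The $\omega_z$ are the coefficients of $\omega(\chi_L)$, so they lie in $E_m^r$ and span a space of dimension at least $c$.
\end{proof}

\begin{prop}\label{prop_low}
Let $d<r$. Then $\dim E^d_m\le1$, and $E^d_m=0$ unless $3$ divides $d$.
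\end{prop}

\begin{proof}
We may assume that $d\ge1$. Let $f\in E^d_m$. We first reduce to the case $m=2d+3$.

If $|v|=2$, then $s_v$ is a transposition of coordinates. Either it fixes $S$, or we have $S=S_0+\qf w$ and $s_vS=S_0+\qf{w+v}$ with $S_0=S\cap v^\perp$. Since $f(S_0+\qf v)=0$, we see that $f$ is invariant under permutations. Next, suppose that the support of $S$ has at least $2d+2$ elements. By a dimension count, $S$ lies in an isotropic $S'\subset V_m$ of dimension $d+1$ with the same support. The map $\ell\mapsto f(\ker\ell)$, extended by $0\mapsto0$, is linear on the dual of $S'$, and this dual is spanned by the coordinates. So $f(S)$ is a sum of values of $f$ on subspaces with smaller support. It follows that the restriction $E^d_m\to E^d_{2d+3}$ is injective.

Now let $d=r-1$ and $V=V_m$. Put $\hat V=P\perp V$, where $P$ is a symplectic plane. Define $\sigma:\cU(\hat V)\to\cB(V)$ by summing over the refinements of $P$. A Lagrangian $\hat L$ of $\hat V$ is of one of two kinds. Either it is the sum of a line of $P$ and a Lagrangian of $V$, and then $\sigma(\chi_{\hat L})=0$. Or it projects onto $P$, and then $\hat L\cap V$ has dimension $r-1$ and $\sigma(\chi_{\hat L})=\chi_{\hat L\cap V}$. Every isotropic subspace of dimension $r-1$ arises in this way. So $\sigma$ induces a surjection
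\[ \cU(\hat V)/(\cU(P)\otimes\cU(V))\longrightarrow\cF_{r-1}(V). \]
By \eqref{eq_li} and proposition \ref{prop_top}, the source has dimension $(4^r-1)/3$. By \eqref{eq_count} this map is bijective, and \eqref{eq_basis} is a basis of $\cF_{r-1}(V)$.

Put $\hat f(\hat L)=0$ for the first kind, and $\hat f(\hat L)=f(\hat L\cap V)$ for the second. We check that $\hat f$ has sum zero on the three Lagrangians containing an isotropic $\hat S$ of dimension $r$. There are three cases, according to the projection of $\hat S$ to $P$.
\begin{itemize}
\item If the projection is zero, all three are of the first kind.
\item Suppose it is a line $\qf e$. If $e\in\hat S$, all three are again of the first kind. Otherwise one of them contains $e$, while the other two project onto $P$ and both meet $V$ in $\hat S\cap V$.
\item If it is $P$, then $S=\hat S\cap V$ has dimension $r-2$. The three Lagrangians meet $V$ in the subspaces given by the three lines of the plane $(\hat S^\perp\cap V)/S$, and we use the linearity of $f$.
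\end{itemize}
So $\hat f$ defines a linear form on $\cU(\hat V)$, which factors through $\sigma$. We obtain a linear form $\lambda$ on $\cF_{r-1}(V)$ with $\lambda(\chi_S)=f(S)$ for $\dim S=r-1$. It kills $\cF_{r-2}$, by \eqref{eq_three} with $v\cdot w=0$. Since $f\in E^d_m$, it also kills the elements of \eqref{eq_basis} with $D\ne\emptyset$. The only remaining basis element is $\mu_{d/3}$, if $3$ divides $d$.
\end{proof}

\section{The fundamental invariants}

We keep $m=2r+1$. To square classes $a_1,\dots,a_m$ with $\qf{1,a_1,\dots,a_m}\in I^2(K)$ we attach the map
\[ a(v)=(-1)^{|v|/2}\prod_i a_i^{v_i}\qquad(v\in V_m). \]
This is a bijection onto the set of maps considered in section 1, with inverse $a_i=-a(\mathbf 1+\eps_i)$. The algebra $C(a)$ is the even Clifford algebra of $\qf{a_1,\dots,a_m}$, so it is split exactly when $\qf{1,a_1,\dots,a_m}\in I^3(K)$. We thus have a surjection $Y_{V_m}\to X_m$.

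If $v=\eps_i+\eps_l$, the moves along $v$ are the rediagonalizations of $\qf{a_i,a_l}$. By Witt's chain equivalence theorem and lemma \ref{lem_move}, we get the following criterion, which holds for the same reason in even dimension.
\begin{itemize}
\item[(C)] An invariant of diagonalizations depends only on the isometry class if and only if, whenever two of the variable entries are $t$ and $-t$, its value is independent of $t$.
\end{itemize}
In particular, the $d$-symbol of a cohomological invariant of $X_m$ of order $\le d$ lies in $E^d_m\otimes H(k)$.

Let $a\in Y_V(K)$, and let $Q$ be an even refinement. The formula $y_v\mapsto(-1)^{Q(v)}y_v$ defines an orthogonal involution on $C(a)$, which is a tensor product of involutions on quaternion algebras. Becher's theorem \cite{Bec} says that such an involution on a split algebra is adjoint to a Pfister form. We denote this $r$-fold Pfister form by $\pi_Q(a)$. It is unique, since similar Pfister forms are isometric.

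\begin{lem}\label{lem_pi}
Let $a\in Y^v(K)$. If $Q(v)=1$, then $\pi_Q(a)=0$ in $W(K)$. If $Q(v)=0$, then $\pi_Q(a)=\qf{1,a(w)}\pi_{\bar Q}(\bar a)$, where $\bar Q$ is the refinement induced on $v^\perp/\qf v$, and $w$ is any vector with $v\cdot w=1$ and $Q(w)=0$.
\end{lem}

\begin{proof}
Scale $y_v$ so that $y_v^2=1$. If $Q(v)=1$, the involution exchanges the idempotents $(1\pm y_v)/2$, so it is hyperbolic. Otherwise $y_v$ and $y_w$ are symmetric, and the involution on the quaternion algebra they generate is adjoint to $\qf{1,a(w)}$. The centralizer of this subalgebra is $C(\bar a)$.
\end{proof}

\begin{propdef}\label{prop_Pi}
For $z\in J_m$, the sum
\[ \Pi_z=\sum_{\kappa(u)=2z}\pi_{Q_u} \]
is a Witt invariant of $X_m$ of degree $r$. The $r$-symbol of $e_r\circ\Pi_z$ is $\omega_z$. On $X_m(\R)$, $\Pi_z$ takes the value $2^r$ at $8z$ and the value $0$ elsewhere.
\end{propdef}

\begin{proof}
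Let $|v|=2$ and $a\in Y^v$. By lemma \ref{lem_pi}, only the terms with $Q_u(v)=0$ contribute. On these, $u\mapsto u+v$ preserves $\kappa(u)$ and $\bar Q_u$. If $w$ is suitable for $Q_u$ in the lemma, then $w+v$ is suitable for $Q_{u+v}$, and $a(w+v)=-a(w)$. The two terms thus add up to $2\pi_{\bar Q_u}(\bar a)$, which depends only on $\bar a$. So (C) applies.

Applying the lemma repeatedly gives $\res_L(e_r\circ\pi_Q)=\chi_L(Q)$, whence the symbol. Over $\R$, $\pi_Q(a)$ is definite if $(-1)^{Q(v)}a(v)>0$ for all $v$, and hyperbolic otherwise. The first case means that $Q=Q_u$, where $u$ records the negative entries $a_i$. The signature of $\qf{1,a_1,\dots,a_m}$ is then $4\kappa(u)$.
\end{proof}

\begin{defi}\label{def_h}
For $m=2r+1$ and $j\ge0$, we define a Witt invariant of $X_m$ of degree $d_j=\min(3j,r)$ by
\[ h_m^j=g^j\quad\text{if }3j<r,\qquad h_m^j=\sum_{z\in J_m}\gamma_j(z)\Pi_z\quad\text{if }3j\ge r. \]
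For $A=H$, we write $h_m^j$ for its composition with $e_{d_j}$.
\end{defi}

Note that $h_m^j=0$ for $j>N_m$, and that over $\R$ we have $h_m^j(8z)=2^{d_j}\gamma_j(z)$. Put $\rho_j=1$ if $3j<r$, and $\rho_j=\rho$ otherwise. For $i\ge1$, put $\psi_i=\rho^2$, $\rho$ or $1$, according as $6i\le r$, $6i=r+1$ or $6i\ge r+2$.

\begin{prop}\label{prop_rel}
On $X_m$ we have $g^j=\rho^{3j-d_j}h_m^j$. If $r\ge1$, then on $X_{m-2}$ we have
\[ h_m^j=\rho_jh_{m-2}^j,\qquad \tld{h_m^{2i-1}}=-\delta\rho_{2i-1}h_{m-2}^{2i-1},\qquad \tld{h_m^{2i}}=\psi_ih_{m-2}^{2i-1}. \]
\end{prop}

\begin{proof}
It suffices to treat $A=W$. On $Y^L$ the entries $a_i$ are signed monomials in the coordinates $t_1,\dots,t_r$. By lemma \ref{lem_pi} and the description of $g^j$ by exterior powers, the restrictions of $g^j$ and $h_m^j$ to $Y^L$ are given by elements of
\[ R=\Z[t_1,\dots,t_r]/(t_1^2-1,\dots,t_r^2-1) \]
which do not depend on $k$; here $t_i$ stands for $\qf{t_i}$. The same holds for $h_m^j$ and $\tld{h_m^j}$ on the families $Y^{L'}$ with $L'\subset V_{m-2}$. Indeed, $\qf t\qf{1,a_1,\dots,a_{m-2}}$ is represented in $Y_{V_m}$ by $(ta_1,\dots,ta_{m-2},t,-1)$, which lies in $Y^L$ for $L=L'+\qf{\mathbf 1+\eps_m}$.

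An element of $R$ is determined by its values at $t_i=\pm1$. So by corollary \ref{cor_detect} it is enough to check the formulas on real forms. There they follow from $\gamma_{2i-1}(-z)=-\gamma_{2i-1}(z)$ and $\gamma_{2i}(-z)=\gamma_{2i}(z)+\gamma_{2i-1}(z)$.
\end{proof}

\section{Classification of invariants}

\begin{thm}\label{thm_main}
Let $k$ be any field of characteristic not 2, and let $A=W$ or $A=H$. Let $m\ge3$ and $r=\lfloor (m-1)/2\rfloor$. Then
\[ \Inv(X_m,A)=\bigoplus_{j=0}^{N_m}A(k)\,h_m^j\ \oplus\ T_m, \]
where the summands are as follows.
\begin{itemize}
\item The invariants $h_m^j$ are linearly independent over $A(k)$, and $h_m^j=g^j$ if $3j<r$. For odd $m$ they are those of definition \ref{def_h}.
\item The degree of $h_m^j$ is $r+1$ if $m$ and $j$ are both even and $3j\ge r+3$. In all other cases it is $\min(3j,r)$.
\item If $m\equiv0$ or $2\pmod{12}$, then $T_m$ is isomorphic to $\{c\in A(k):\rho c=0\}$, with degrees raised by $r+1$. Otherwise $T_m=0$.
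\end{itemize}
\end{thm}

\begin{proof}
\emph{Odd dimension, $A=H$.} Filter $\Inv(X_m,H)$ by the order. By proposition \ref{prop_symbol}, the quotient of index $d$ embeds in $E^d_m\otimes H(k)$. So it suffices to show that the symbols of the $h^j_m$ of degree $d$ form a basis of $E^d_m$, for every $d\le r$.

Let $3j<r$. For degree reasons, $g^j$ has order $\le3j$ and its $3j$-symbol takes values in $H^0(k)=\F$. To see that this symbol is non-zero, we may assume $k$ algebraically closed. If it were zero, the lower symbols would vanish too, since they take values in $H^{>0}(k)=0$. Then $g^j$ would be zero on $X_m$. But take independent generic 3-fold Pfister forms $\varphi_i$. For suitable scalars $t_i$, the class $\sum_{i=1}^j\qf{t_i}\varphi_i$ lies in $X_{6j+2}\subset X_m$, and $g^j$ is non-zero on it. With proposition \ref{prop_low}, this settles all $d<r$.

By proposition \ref{prop_top}, there are exactly $\dim E^r_m$ invariants $h^j_m$ with $3j\ge r$ and $j\le N_m$. By proposition \ref{prop_Pi} their symbols do not depend on $k$, so we can test their independence over $\R$. A sum of these invariants with zero $r$-symbol is a combination of the $g^j$ with $3j<r$, by the previous paragraph. Evaluating on $X_m(\R)$ gives a relation modulo 2 between the $\gamma_j$ on $J_m$. Since $(\gamma_j(z))$ is unitriangular, the sum is empty.

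\smallskip
\emph{Odd dimension, $A=W$.} Restricting the $h_m^j$ to the $Y^L$ defines a map $\Z^{N_m+1}\to\bigoplus_LR$, as in the proof of proposition \ref{prop_rel}. It is injective modulo every odd prime, by evaluation on real forms. It is also injective modulo 2. Indeed, take a non-empty sum of distinct $h_m^j$ over $\mathbb C$, and let $d$ be the lowest degree that occurs. Its image under $e_d$ is non-zero by the case $A=H$, and so is non-zero on some $Y^L$.

The map therefore has a left inverse. Tensoring with $W(k)$ and using (A), we get $W(k)$-linear forms $\ell_j$ on $\Inv(X_m,W)$ such that $\ell_j(h_m^j)=1$ and $\ell_j(h_m^l)=0$ for $l\ne j$. They send invariants of degree $N$ into $I^{N-r}(k)$. In particular the $h^j_m$ are independent.

Now let $\alpha\in\Inv(X_m,W)$. Using the case $A=H$ repeatedly, we find for every $N$ a combination $\sum c_jh_m^j$ which differs from $\alpha$ by an invariant of degree $N$. Then $c_j\equiv\ell_j(\alpha)$ modulo $I^{N-r}(k)$. So $\alpha-\sum\ell_j(\alpha)h_m^j$ takes values in $I^{N-r}$ for all $N$, and is zero.

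\smallskip
\emph{Even dimension.} We keep $m=2r+1$ and compute the invariants of $X_{m+1}$. Such an invariant $\alpha$ is determined by the pair $\alpha_0,\alpha_1\in\Inv(X_m,A)$ such that
\[ \alpha(\qf tx)=\alpha_0(x)+\{t\}\alpha_1(x)\qquad(x\in X_m). \]
Conversely, this formula attaches to any pair an invariant of diagonal forms of dimension $m+1$ in $I^3$, where $t$ is the first entry. It is unchanged by rediagonalizing the other entries. By (C), it comes from $X_{m+1}$ if and only if its value on $\qf{t,-t}\perp q$ is independent of $t$. This says that $\alpha_1=\tld{\alpha_0}$ on $X_{m-1}$. An invariant $\beta$ of $X_{m-1}$ vanishes exactly when $\beta$ and $\tld\beta$ vanish on $X_{m-2}$. So the condition is
\[ \alpha_1=\tld{\alpha_0}\quad\text{and}\quad\tld{\alpha_1}+\delta\alpha_1=0\qquad\text{on }X_{m-2}. \]

Write $\alpha_0=\sum b_jh_m^j$ and $\alpha_1=\sum c_jh_m^j$. By proposition \ref{prop_rel}, the condition becomes $c_0=0$ together with
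\[ \rho_{2i}c_{2i}=\psi_ic_{2i}=0,\qquad \psi_ib_{2i}=\rho_{2i-1}(c_{2i-1}+\delta b_{2i-1}) \]
for $1\le i\le\lfloor(r+1)/4\rfloor$, up to two boundary cases treated below. The coefficient $b_0$ gives $h^0_{m+1}=1$. For each $i$ we have the solution $h_{m+1}^{2i-1}=(h_m^{2i-1},-\delta h_m^{2i-1})$. After subtracting a multiple of it we may assume that $b_{2i-1}=0$, and there are three cases.
\begin{itemize}
\item If $6i<r$, then $\rho_{2i-1}=\rho_{2i}=1$. The solutions are the multiples of $h_{m+1}^{2i}=(h_m^{2i},\rho^2h_m^{2i-1})$, which is $g^{2i}$.
\item If $6i=r$ or $6i=r+1$, then $\rho_{2i-1}=1$, and $\rho_{2i}=\rho$ divides $\psi_i$. We get the multiples of $h_{m+1}^{2i}=(h_m^{2i},\psi_ih_m^{2i-1})$, of degree $r$, and in addition the pairs $(0,ch_m^{2i})$ with $\rho c=0$. The latter form $T_{m+1}$. This case occurs exactly when $m+1\equiv0,2\pmod{12}$.
\item If $6i\ge r+2$, then $\psi_i=1$. The solutions are the multiples of $h_{m+1}^{2i}=(\rho_{2i-1}h_m^{2i},h_m^{2i-1})$. Its degree is $r$ if $6i=r+2$, and $r+1$ otherwise.
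\end{itemize}
The boundary cases are $r=4i$ and $r=4i-1$, and both fall under the third item. If $r=4i$, then $h_{m-2}^{2i}=0$ and the equation $\rho_{2i}c_{2i}=0$ is absent, but it follows from $\psi_ic_{2i}=0$. If $r=4i-1$, then $h_m^{2i}$, $h_{m-2}^{2i-1}$ and $h_{m-2}^{2i}$ are zero, and $b_{2i-1}$ and $c_{2i-1}$ are unconstrained. In both cases the same two generators form a basis of the solutions.
\end{proof}

\begin{coro}\label{cor_stable}
The restriction $\Inv(I^3,H^d)\to\Inv(X_m,H^d)$ is bijective for $m\ge2d+3$. For every $d\ge10$, it is not surjective when $m=2d+2$.
\end{coro}

\begin{proof}
If $m\ge 2d+3$, then $d<r$, and the target is $\bigoplus_{3j\le d}H^{d-3j}(k)g^j$. Since $I^3$ is the union of the $X_m$, so is the source. If $m=2d+2$, the number of $h_m^j$ of degree $d$ is $\lfloor(d+1)/4\rfloor+1-\lceil d/6\rceil$. For $d\ge10$ this is at least 1, and at least 2 when $3$ divides $d$.
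\end{proof}

\section{Invariants of spin groups}

\begin{thm}\label{thm_spin}
Let $m\ge3$ and $r=\lfloor(m-1)/2\rfloor$. Then $\Inv(\Spin_m,H)$ is the direct sum of $\Inv(X_m,H)$ and a free $H(k)$-module. This free module has one generator, of degree $r+1$, if $m\equiv\pm1\pmod8$. It has two generators, of degrees $r+1$ and $r+2$, if $m\equiv0\pmod 8$. It is zero otherwise.
\end{thm}

\begin{proof}
The fibres of $H^1(K,\Spin_m)\to X_m(K)$ are the orbits of $H^1(K,\mu_2)$. For an invariant $\alpha$, (A) gives $\alpha(t\cdot\eta)=\alpha(\eta)+\{t\}\alpha'(\eta)$. Expanding $\alpha(st\cdot\eta)$ shows that $\alpha'$ is constant on orbits, so it is an invariant of $X_m$. The kernel of $\alpha\mapsto\alpha'$ is $\Inv(X_m,H)$, and we have to find its image.

Let $q$ be the $m$-dimensional form attached to $\eta$. We claim that $\alpha'(\eta)=0$ if $q$ has a subform $q_0$ with trivial signed discriminant and $\dim q_0\equiv2\pmod4$. In this case the centre of $\Spin(q_0)$ contains a subgroup $\mu_4$ which contains our $\mu_2$. Twisting by $\eta$, we obtain from $\alpha$ an invariant $\beta$ over $K$ of classes modulo fourth powers, with $\beta(t^2)=\alpha(t\cdot\eta)$. We may assume $K$ perfect. As in lemma \ref{lem_move}, $\beta(T)$ is unramified away from $0$ and $\infty$, so $\beta(T)=x+\{T\}y$ with $x,y\in H(K)$. Hence $\beta(T^2)=x$, which proves the claim.

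Let $m$ be odd, and put $Q^0(v)=|v|/2$. This refinement is even exactly when $m\equiv\pm1\pmod8$. By the claim, $\alpha'$ vanishes on $X_{m-2}$, where the $g^j$ with $3j<r$ remain independent. So $\alpha'$ is determined, among invariants vanishing on $X_{m-2}$, by its $r$-symbol. By the claim again, this symbol is supported on the Lagrangians with $Q^0(L)=0$. If $Q^0$ is odd there are none, and $\alpha'=0$. If $Q^0$ is even, any two of them are joined by a sequence of such Lagrangians in which neighbours meet in codimension 1. The third Lagrangian through such an intersection does not satisfy $Q^0(L)=0$, so the symbol takes the same value on all of them. Thus $\alpha'$ is a multiple of $\xi=e_r\circ\pi_{Q^0}$, which vanishes on $X_{m-2}$ by lemma \ref{lem_pi}.

Let $m$ be even. If $m\equiv2\pmod4$, then $\alpha'=0$ by the claim with $q_0=q$. Otherwise, describe $\alpha'$ by a pair of invariants of $X_{m-1}$, as in the proof of theorem \ref{thm_main}. The previous argument applies to both members of the pair. So $\alpha'=0$ unless $8$ divides $m$, and then $\alpha'$ is a combination of $(\xi,0)$ and $(0,\xi)$. These two pairs do define invariants of $X_m$: we have $Q^0(\mathbf 1+\eps_{m-1})=1$ in $V_{m-1}$, so $\xi$ vanishes on $X_{m-2}$ by lemma \ref{lem_pi}.

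It remains to realize these invariants, which are independent over $H(k)$ since the symbol of $\xi$ takes the value 1. For $m\equiv0,\pm1\pmod8$, the spin representation (a half-spin representation if $m$ is even) is orthogonal of dimension $2^r$. Twisting it by $\eta$ gives a form $s_\eta$, with $s_{t\cdot\eta}\simeq\qf ts_\eta$. Its adjoint involution is the canonical involution on the even Clifford algebra of $q$, or on one of its components, and this is the involution defined by $Q^0$. So $s_\eta\simeq\qf c\pi_{Q^0}$ for some $c$. The invariant
\[ \zeta(\eta)=e_{r+1}(\pi_{Q^0}-s_\eta)=\{c\}\xi \]
has $\zeta'=\xi$, or $\zeta'=(\xi,0)$ if $m$ is even. If $8$ divides $m$, let $t$ be a non-zero value of $q$. Then $\{t\}\{c\}\xi$ depends neither on $t$ nor on $c$, since $\{t\}\xi$ and $\{c\}\xi$ do not. This invariant of degree $r+2$ maps to $(0,\xi)$.
\end{proof}

\begin{ex}
The non-constant generators of $\Inv(\Spin_m,H)$ have the following degrees. A star marks the summand $T_m$, which is free of rank 1 when $-1$ is a square.
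\[
\begin{array}{c|l||c|l}
m&\text{degrees}&m&\text{degrees}\\ \hline
7&3,4&14&3,6,7^*\\
8&3,4,4,5&15&3,6,7,8\\
9&3,4,5&16&3,6,7,8,8,9\\
10&3,4&17&3,6,8,8,9\\
11&3,5&18&3,6,8,9\\
12&3,5,6^*&19&3,6,9,9\\
13&3,6&20&3,6,9,10
\end{array}
\]
For $m\le14$ these are the degrees of the invariants found in \cite{Ro,Gar}.
\end{ex}

\section{Higher powers of the fundamental ideal}

Our chain lemma is specific to the Clifford invariant, and we do not have a classification in fixed dimension for $I^n$ with $n\ge4$. A weaker form of corollary \ref{cor_stable} does hold for all $n$. For even $m$, write $X^n_m=\Quad_m\cap I^n$, seen as a subfunctor of $I^n$.

\begin{prop}\label{prop_higher}
Suppose that $k$ has characteristic 0, and let $n\ge1$. For even $m\ge2^d+2^n$, the restriction $\Inv(I^n,H^d)\to\Inv(X_m^n,H^d)$ is bijective.
\end{prop}

\begin{proof}
By \cite[\S4.2]{OVV}, $H^d(K)\to H^d(K(q))$ is injective when $\dim q>2^d$. Iterating, we embed any $K$ in a field $K'$ over which all such forms are isotropic, with $H^d(K)\to H^d(K')$ injective. Then $I^n(K')=X^n_{m-2^n}(K')$, which proves that the restriction is injective.

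Let $\alpha\in\Inv(X^n_m,H^d)$. Garrel's construction of the shifting operator \cite[3.1]{G} gives $\alpha^+\in\Inv(X^n_{m-2^n},H^{d-n})$ such that $\alpha(x+\varphi)=\alpha(x)+e_n(\varphi)\alpha^+(x)$ for all $n$-fold Pfister forms $\varphi$. If $d\le n$, then $\alpha^+$ is constant. If $d>n$, then $m-2^n\ge2^{d-n}+2^n$, so $\alpha^+$ extends to $I^n$ by induction on $d$. In either case, \cite[3.3, 4.9]{G} gives $\beta\in\Inv(I^n,H^d)$ with $\beta^+=\alpha^+$ on $X^n_{m-2^n}$. Then $\alpha-\beta$ is constant on each $I^n(K')$, since this group is generated by Pfister forms. Hence $\alpha-\beta$ is constant.
\end{proof}

\end{document}
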